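# Beyond mass action: Permanence of reaction networks with arbitrary increasing activities

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this work we prove that weakly reversible and, more generally, endotactic reaction networks are permanent when each concentration in the law of mass action is replaced by an activity, given by an arbitrary increasing homeomorphism of $(0,\infty)$. The rate coefficients may vary in time between positive bounds. Eventually the activities differ from those at a reference point of the compatibility class by a factor which does not depend on the activity functions. As a consequence, the global attractor property of complex balanced systems, recently established for mass action, holds for all continuous strictly increasing activities vanishing at zero, including saturating ones. The main ingredient is a fixed point theorem for discontinuous limits of gradient maps, which yields a piecewise affine Lyapunov function whose slopes can be chosen before the kinetics is known. The same function shows that arbitrary products of Bregman projections onto finitely many polyhedra are bounded, uniformly over separable kernels. An explicit example shows that this fails without separability.

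**Keywords**: reaction networks, permanence, global attractor conjecture, generalized kinetics, Bregman projections, fixed point theorems

**AMS Subject Classification**: 34D23, 37C75, 47H10, 80A30, 90C25, 92C42

## 1 Introduction

### 1.1 Permanence of reaction networks

The work of Horn and Jackson [11] started a long effort to read off the behavior of a chemical system from its reaction graph alone. This paper concerns one of the central questions in that effort, namely whether species can die out or grow without bound, and answers it for a class of kinetics much larger than mass action.

A reaction network on $d$ species consists of reactions $\alpha_j\to\beta_j$, $j=1,\dots,m$, between complexes $\alpha_j,\beta_j\in\mathbb R^d$. We write $v_j:=\beta_j-\alpha_j$ and $S:=\operatorname{span}\{v_1,\dots,v_m\}$. Under mass action, the concentrations $y\in(0,\infty)^d$ satisfy
$$\dot y=\sum_{j=1}^m k_j\prod_{i=1}^d y_i^{\alpha_{j,i}}\,v_j \tag{1.1}$$
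and remain in their compatibility class, which is the part of $y(0)+S$ inside the state space. The system is *permanent* if every class has a compact subset in which all solutions from that class eventually stay. The network is *weakly reversible* if every reaction lies on a directed cycle of reactions.

Horn's global attractor conjecture [10] asserts that a complex balanced equilibrium attracts all positive solutions in its class. It follows from the persistence and permanence conjectures for weakly reversible networks [7, 8]. Craciun, Nazarov, and Pantea [7] extended the latter to endotactic networks with variable rates and proved it for two species. Further cases were settled in [2, 5, 9, 18], and a general approach through invariant regions of toric differential inclusions was proposed in [6]. In 2026, two preprints by OpenAI [16, 17] proved boundedness, persistence, and permanence of (1.1) for all weakly reversible networks with constant rates. This gives the global attractor conjecture for mass action; see also [14] for the detailed balanced case.

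### 1.2 General activities and Bregman distances

Mass action describes ideal dilute mixtures. To model saturation, cooperativity, or non-Boltzmann statistics, one replaces each concentration by an increasing *activity* $\theta_i(y_i)$ and obtains
$$\dot y=\sum_{j=1}^m k_j(t)\prod_{i=1}^d \theta_i(y_i)^{\alpha_{j,i}}\,v_j. \tag{1.2}$$
Sontag [20] studied (1.2) for constant rates and strongly connected networks with linearly independent complexes. He showed that solutions approach the set of equilibria, and obtained global stability in classes without boundary equilibria. To the best of our knowledge, it has remained open whether permanence and the global attractor property hold for (1.2) on general weakly reversible networks.

If every quotient $\theta_i(s)/s$ lies between two positive constants, then (1.2) is a mass action system with variable rates. This reduction fails already for $\theta_1(s)=s$ and $\theta_2(s)=s^2$. More generally, arguments for (1.1) use that the chemical potentials $\log y_i$ determine which concentrations dominate the others. For general activities no such information is available, and the relative sizes of the species may change arbitrarily often as the potentials vary.

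The structure that remains is convex duality. Let $x=g(y)$ be the vector of chemical potentials $g_i(y_i):=\log\theta_i(y_i)$. Then $g=\nabla\phi^*$, where $\phi^*$ is the convex conjugate of the separable function
$$\phi(x):=\sum_{i=1}^d\int_0^{x_i}g_i^{-1}(s)\,\mathrm ds. \tag{1.3}$$
Thus (1.2) evolves the dual variable $y$ with a velocity determined by the primal variable $x$. The classical Lyapunov function is the Bregman distance from one reference point $r$,
$$D_\phi^y(r,x):=\phi(r)-\phi(x)-\langle y,r-x\rangle,$$
regarded as a function of $y$. We will use finitely many reference points and let the state select among them through weighted Bregman distances.

### 1.3 Our contributions

**Reaction networks.** Theorem 2 shows that (1.2) is permanent for every endotactic network, all rates $k_j(t)\in[\kappa^{-1},\kappa]$, and all increasing homeomorphisms $\theta_i$ of $(0,\infty)$. Every class contains a point $y^*$ such that all solutions in the class eventually satisfy
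$$(\mathrm e\kappa)^{-C}\le \frac{\theta_i(y_i(t))}{\theta_i(y_i^*)}\le(\mathrm e\kappa)^{C},\qquad i=1,\dots,d,$$
where $C$ depends only on the network. Theorem 3 deduces the global attractor property, also for saturating activities. The choice $\theta_i(s)=s$ gives back the permanence results for mass action, in the extended form conjectured in [7].

**A uniform Lyapunov function.** Piecewise affine barriers whose normals follow the vector $\log y$ go back to [6, 7]. To our knowledge, the device of letting the admissible error depend on the active slope belongs to the mass action work [16, 17], and we claim no novelty for it. What is new is that such functions exist for every $g$, and that one finite set of slopes serves all $g$ at once (Theorem 1). We obtain this from a fixed point theorem without continuity assumptions (Proposition 1).

**Bregman projections.** Aharoni, Duchet, and Wajnryb [1] and Meshulam [15] proved that arbitrary products of orthogonal projections onto finitely many affine subspaces have bounded orbits, even if the subspaces do not intersect. Extensions to polyhedra and to Hilbert spaces can be found in [3, 19]. In another direction, Stewart [21] and Todd [23] bounded a single weighted projection uniformly over all positive diagonal weights. Theorem 4 bounds arbitrary products uniformly over all separable Bregman distances.

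### 1.4 Outline and notation

Section 2 fixes the dynamics and the assumptions, and Section 3 contains the fixed point theorem. In Section 4 we construct the Lyapunov function and prove permanence. Section 5 treats complex balanced systems, Bregman projections, and the role of separability.

We write $|\cdot|$ for the maximum norm, which is also used for distances, and $|\cdot|_1$ for the $1$-norm. We set $Q:=[-1,1]^d$. A map $f$ is *separable* if $f(x)=(f_1(x_1),\dots,f_d(x_d))$. For $r,x\in\mathbb R^d$, the box $[r,x]$ consists of all points whose $i$th coordinate lies weakly between $r_i$ and $x_i$ for every $i$.

## 2 The reaction dynamics

### 2.1 Dynamics in terms of chemical potentials

Let $\Omega=\Omega_1\times\dots\times\Omega_d$ be a product of open intervals. We consider
$$\dot y=F(t,y):=\sum_{j=1}^m k_j(t)\exp\langle\alpha_j,g(y)\rangle\,v_j,\qquad y(0)\in\Omega, \tag{2.1}$$
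which is (1.2) for $\Omega=(0,\infty)^d$ and $g_i=\log\theta_i$. A solution is a locally absolutely continuous curve $y:[0,T)\to\Omega$ satisfying (2.1) almost everywhere. It stays in the class $(y(0)+S)\cap\Omega$.

Under the assumptions below, Carathéodory's theorem provides maximal solutions, and a maximal solution which stays in a compact subset of $\Omega$ is global. Solutions need not be unique. Our statements apply to all of them.

### 2.2 Assumptions

**Assumption 1 (Network and rates).**

- (1A) The network is *endotactic*: whenever $z\in\mathbb R^d$ and $\langle z,v_j\rangle>0$, there is a reaction $j'$ with $\langle z,v_{j'}\rangle<0$ and $\langle z,\alpha_{j'}-\alpha_j\rangle>0$.
- (1B) The functions $k_j$ are measurable with values in $[\kappa^{-1},\kappa]$ for some $\kappa\ge1$.

*Remark 1.* Weakly reversible networks are endotactic [7]. Indeed, if $\langle z,v_j\rangle>0$, then $\langle z,\cdot\rangle$ is not constant on a cycle through reaction $j$. One takes for $j'$ a reaction of this cycle which leaves the set of complexes where $\langle z,\cdot\rangle$ is maximal.

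**Assumption 2 (Chemical potentials).** The map $g:\Omega\to\mathbb R^d$ is separable, and each $g_i:\Omega_i\to\mathbb R$ is an increasing homeomorphism.

**Example 1 (Admissible potentials).** Assumption 2 requires neither differentiability nor any relation between different species. It covers

1. power laws $\theta_i(s)=s^{n_i}$ with arbitrary exponents $n_i>0$;
2. activities which are flat at zero, such as $\theta_i(s)=s\exp(-1/s)$;
3. the Fermi–Dirac potential $g_i(s)=\log\frac{s}{1-s}$ on $\Omega_i=(0,1)$.

Bounded activities, such as Hill functions, are treated in Section 5.1.

## 3 A fixed point theorem without continuity

In this section we study pointwise limits of maps of the form $f^{-1}\circ\nabla c$, where $c$ is convex and $f$ is separable and increasing. For $d=1$ such a limit is nondecreasing, so it has a fixed point by Tarski's theorem [22]. For $d>1$ it need be neither continuous nor order preserving.

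Limits are taken along an ultrafilter $\mathcal U$ on an index set. A statement holds *for most $n$* if the set of indices satisfying it belongs to $\mathcal U$. We use three standard facts:

- Finitely many statements which each hold for most $n$ hold simultaneously for most $n$.
- If a finite disjunction holds for most $n$, so does one of its members.
- Every family in $Q$ or in $[-\infty,\infty]$ has a limit along $\mathcal U$.

**Proposition 1 (Fixed points of limit maps).** *For each $n$ let $f_n:Q\to\mathbb R^d$ be separable with strictly increasing components, and let $R_n\subset Q$, $c_n:R_n\to\mathbb R$, and $G_n:R_n\to Q$ satisfy*
$$c_n(z)\ge c_n(r)+\langle f_n(G_n(r)),z-r\rangle\qquad\text{for all }r,z\in R_n. \tag{3.1}$$
*Suppose that every $r\in Q$ belongs to $R_n$ for most $n$. Then $G(r):=\lim_{\mathcal U}G_n(r)$ has a fixed point in $Q$.*

*Proof.* We select a minimal invariant set and show that it is a single point. Otherwise, a suitable rescaling produces an upper semicontinuous potential on it, whose maximizers form a smaller invariant set. Throughout, $y_n(r):=f_n(G_n(r))$.

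**Step 1 (A minimal set and its barriers).** Call $K\subset Q$ *stable* if it is nonempty and compact and $[r,G(r)]\subset K$ for all $r\in K$. The cube $Q$ is stable, and so is the intersection of any chain of stable sets. By Zorn's lemma there is a minimal stable set $K$. If $K$ is a single point, that point is fixed. Suppose from now on that it is not, and let $\prod_i[a_i,b_i]$ be the smallest box containing $K$.

Minimality implies that
$$\text{for each }s\in[a_i,b_i)\text{ there is }r\in K\text{ with }r_i\le s<G_i(r), \tag{3.2}$$
since otherwise $K\cap\{r_i\le s\}$ would be a smaller stable set. Likewise, for $s\in(a_i,b_i]$ there is $r\in K$ with $G_i(r)<s\le r_i$.

Call $t\in[a_i,b_i]$ a *barrier* of coordinate $i$ if there is no $r\in K$ for which $t$ lies strictly between $r_i$ and $G_i(r)$. Both $a_i$ and $b_i$ are barriers. There are only finitely many barriers. Indeed, a strictly decreasing sequence of barriers would contradict (3.2) at its limit $s$, and increasing sequences are excluded in the same way.

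The open intervals between consecutive barriers are called *gaps*. At least one gap exists, and we denote the midpoint of a gap $J$ by $t_J$. By definition,
$$\begin{gathered}\text{each nonempty open interval between }r_i\text{ and }G_i(r),\ r\in K,\text{ lies in one gap,}\\ \text{and these intervals cover all gaps of coordinate }i.\end{gathered} \tag{3.3}$$
A *cell* is a product of $d$ sets, the $i$th of which is a gap or a single barrier of coordinate $i$. In the first case we call the coordinate *free*. There are finitely many cells, and the closure of a cell is a union of cells.

Let $Z\subset K$ contain exactly one point from each cell that meets $K$. Fix $\varepsilon_0>0$ smaller than one third of the length of every gap, and smaller than the distance from $K$ to every cell whose closure misses $K$.

**Step 2 (Rescaling).** Let $\ell_{n,i}$ be a continuous function on $[a_i,b_i]$ with slope $f_{n,i}(t_J)$ on each gap $J$. It is convex. For $r\in K\cap R_n$ put
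$$w_n(r):=c_n(r)-\sum_i\ell_{n,i}(r_i),$$
and define
$$h_{n,i}(s):=f_{n,i}(s)-f_{n,i}(t_J)\quad\text{if }s\in J,\qquad \xi_{n,i}(r):=y_{n,i}(r)-f_{n,i}(t_J)\quad\text{if }r_i\in J.$$
For fixed $r,z\in K$ and most $n$, inequality (3.1) reads
$$w_n(z)-w_n(r)\ge\sum_i\big[y_{n,i}(r)(z_i-r_i)-\ell_{n,i}(z_i)+\ell_{n,i}(r_i)\big]. \tag{3.4}$$
We record two special cases. If $r$ lies in a cell $\sigma$ and $z\in K\cap\overline\sigma$, then
$$w_n(z)-w_n(r)\ge\sum_{i\text{ free}}\xi_{n,i}(r)(z_i-r_i). \tag{3.5}$$
Next, call $z$ a *move* from $r$ if each $z_i$ either equals $r_i$ or lies strictly between $r_i$ and $G_i(r)$. Let $z$ be a move, and for each changed coordinate choose any $s_i$ strictly between $r_i$ and $G_i(r)$. For most $n$ the number $s_i$ also lies strictly between $r_i$ and $G_{n,i}(r)$, so that
$$w_n(z)-w_n(r)\ge\sum_{i:\,z_i\ne r_i}h_{n,i}(s_i)(z_i-r_i). \tag{3.6}$$

Let $M_n$ be the largest modulus among the finitely many numbers
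$$h_{n,i}(\inf J+\varepsilon_0),\quad h_{n,i}(\sup J-\varepsilon_0),\quad \xi_{n,i}(p),\quad w_n(p)-w_n(q). \tag{3.7}$$
Here $J$ runs over the gaps of coordinate $i$, the points $p,q$ run over $Z$, and $\xi_{n,i}(p)$ is included whenever $p_i$ lies in a gap. Strict monotonicity of $f_{n,i}$ gives $M_n>0$. Fix $p_0\in Z$ and define, with values in $[-\infty,\infty]$,
$$w(r):=\lim_{\mathcal U}\frac{w_n(r)-w_n(p_0)}{M_n},\qquad h_i(s):=\lim_{\mathcal U}\frac{h_{n,i}(s)}{M_n},\qquad \xi_i(r):=\lim_{\mathcal U}\frac{\xi_{n,i}(r)}{M_n}.$$
On each gap $J$, the function $h_i$ is nondecreasing and vanishes at $t_J$.

**Step 3 (The limits are finite).** We claim that $|w|\le2d+1$ on $K$. The lower bound follows from (3.5), used with the point of $Z$ in the same cell as base point.

For the upper bound let $r\in K$, so that $G(r)\in K$. Round each coordinate of $G(r)$ which is within $\varepsilon_0$ of a barrier to that barrier, and let $\tau$ be the cell containing the resulting point. By the choice of $\varepsilon_0$, the set $\overline\tau$ meets $K$ and hence contains some $q\in Z$. Consider the summands of (3.4) with $z=q$.

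- Suppose that coordinate $i$ was rounded. For most $n$, the number $G_{n,i}(r)$ lies above the midpoint of the gap to the left of $q_i$ and below the midpoint of the gap to its right, whenever these gaps exist. Thus $y_{n,i}(r)$ is a subgradient of $\ell_{n,i}$ on $[a_i,b_i]$ at $q_i$, and the summand is nonnegative.
- Otherwise, $G_i(r)$ lies in a gap $J$ at distance greater than $\varepsilon_0$ from its ends, and $r_i,q_i\in\overline J$. For most $n$ we have $|y_{n,i}(r)-f_{n,i}(t_J)|\le M_n$, so the summand is at least $-2M_n$.

Hence $w(r)\le w(q)+2d\le2d+1$.

Suppose that $h_i(s)=+\infty$ for some $s$ in a gap. Take $r$ from (3.2), a move changing only coordinate $i$, and $s_i\in(s,G_i(r))$. Then (3.6) contradicts the boundedness of $w$. The value $-\infty$ is excluded symmetrically, so $h_i$ is finite.

If $r_i$ and $s$ lie in the same gap $J$, then monotonicity of $f_{n,i}$ gives
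$$\xi_i(r)>h_i(s)\ \Rightarrow\ G_i(r)\ge s,\qquad \xi_i(r)<h_i(s)\ \Rightarrow\ G_i(r)\le s. \tag{3.8}$$
Moreover $G_i(r)\in\overline J$. Let $r^{(i)}\in K$ be the point obtained from $r$ by replacing $r_i$ with $G_i(r)$. If $G_i(r)\neq r_i$, then (3.5) yields
$$\xi_i(r)\,(G_i(r)-r_i)\le w(r^{(i)})-w(r)\le4d+2. \tag{3.9}$$
If $\xi_i(r)=\pm\infty$, then by (3.8) the number $G_i(r)$ is the corresponding end of $J$, which contradicts (3.9). Thus $\xi_i$ is finite as well. Consequently (3.5) and (3.6) hold for $w,h_i,\xi_i$ in place of $w_n,h_{n,i},\xi_{n,i}$.

**Step 4 (Upper semicontinuity of $w$).** Let $r^k\to r$ in $K$. After passing to a subsequence, all $r^k$ lie in one cell $\sigma$, and $\xi_i(r^k)$ converges in $[-\infty,\infty]$ for each free $i$. By (3.5),
$$w(r)-w(r^k)\ge\sum_{i\text{ free}}\xi_i(r^k)(r_i-r_i^k).$$
The terms with bounded $\xi_i(r^k)$ tend to zero. If $\xi_i(r^k)\to+\infty$ and $J$ is the $i$th factor of $\sigma$, then $G_i(r^k)\to\sup J$ by (3.8). Now (3.9) forces $r_i=\sup J$, so the corresponding term is eventually nonnegative. The case $\xi_i(r^k)\to-\infty$ is symmetric. Therefore $w$ is upper semicontinuous on $K$.

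**Step 5 (A potential).** We would like to subtract primitives of the $h_i$ from $w$. Since $h_i$ need not be integrable near the barriers, we truncate. For $0<\varepsilon\le\varepsilon_0$ and $s\in J$, let $h_i^\varepsilon(s)$ be the value of $h_i$ at the point of $[\inf J+\varepsilon,\sup J-\varepsilon]$ nearest to $s$. Define
$$u^\varepsilon(r):=w(r)-\sum_i\int_{a_i}^{r_i}h_i^\varepsilon(s)\,\mathrm ds,\qquad U(r):=\limsup_{\varepsilon\to0}\Big(u^\varepsilon(r)-\max_{p\in Z}u^\varepsilon(p)\Big).$$
Each $u^\varepsilon$ is upper semicontinuous by Step 4. We have $U\le0$ on $Z$, with equality at some point because $Z$ is finite. If $r\in K$ lies in the same cell $\sigma$ as $p\in Z$, then
$$U(r)=U(p)+\Delta(r),\qquad\text{where}\quad\Delta(r):=w(r)-w(p)-\sum_i\int_{p_i}^{r_i}h_i(s)\,\mathrm ds\in\mathbb R.$$
In particular $U<+\infty$ on $K$.

The function $U$ is upper semicontinuous. To see this, it suffices to consider $r^k\to r$ with all $r^k$ in the cell $\sigma$ of one point $p\in Z$. Let $\varepsilon$ be smaller than the distance from each free coordinate of $p$ to the barriers. Since $h_i$ is nondecreasing on each gap, we have
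$$\int_{p_i}^{s}h_i^\varepsilon\le\int_{p_i}^{s}h_i\qquad\text{for every }s\text{ in the gap containing }p_i.$$
Hence $u^\varepsilon(r^k)-u^\varepsilon(p)\ge\Delta(r^k)$ for all $k$, and therefore $u^\varepsilon(r)-u^\varepsilon(p)\ge\limsup_k\Delta(r^k)$. Letting $\varepsilon\to0$ gives
$$U(r)\ge U(p)+\limsup_k\Delta(r^k)=\limsup_kU(r^k).$$

Now let $z$ be a move from $r$. For small $\varepsilon$ and each changed coordinate, monotonicity gives $\int_{r_i}^{z_i}h_i^\varepsilon\le h_i(z_i)(z_i-r_i)$. Together with (3.6) we obtain
$$U(z)\ge U(r)+\sum_{i:\,z_i\ne r_i}\big(h_i(s_i)-h_i(z_i)\big)(z_i-r_i) \tag{3.10}$$
for all $s_i$ strictly between $r_i$ and $G_i(r)$. The choice $s_i=z_i$ shows that $U(z)\ge U(r)$.

**Step 6 (Contradiction).** The function $U$ attains a finite maximum on $K$, and its maximizers form a compact set. This set contains all moves from its points. Since the moves from $r$ are dense in $[r,G(r)]$, it is stable. By minimality, $U$ is constant on $K$.

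Use (3.10) for moves that change only coordinate $i$, with $s_i$ between $z_i$ and $G_i(r)$. It follows that $h_i$ is constant on the open interval between $r_i$ and $G_i(r)$, for every $r\in K$. By (3.3), $h_i$ is locally constant on each gap, and therefore $h_i\equiv0$.

Consequently $U=w-\max_Zw$, so $w$ is constant on $K$. If $\xi_i(p)\ne0$ for some $p\in Z$, then by (3.8) the number $G_i(p)$ is the end of the gap in the direction of the sign of $\xi_i(p)$. In that case (3.9) gives $w(p^{(i)})>w(p)$, which is impossible.

We have shown that each number in (3.7), divided by $M_n$, has limit zero. However, one of them has modulus $M_n$ for most $n$. This contradiction shows that $K$ is a single point. $\square$

## 4 Permanence for arbitrary activities

The proof of permanence has two parts. We first construct a convex piecewise affine function of $y$ whose active slopes approximate $g(y)$. Then we show that it decreases along solutions until $g(y)$ is close to $S^\perp$.

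### 4.1 Construction and properties of the Lyapunov function

The next theorem resembles Cousin's lemma on tagged partitions which are fine for a given gauge $E$. Here the partition has to be induced by a convex function, and the tags have to be independent of $f$. No regularity of $E$ is assumed.

**Theorem 1 (Uniform choice of slopes).** *For every function $E:Q\to(0,\infty)$ there is a finite set $R\subset Q$ with the following property. For every separable $f:Q\to\mathbb R^d$ with continuous, strictly increasing components there is $c:R\to(-\infty,\infty]$, not identically $\infty$, such that for all $x\in Q$,*
$$r\in\operatorname*{arg\,max}_{z\in R}\big\{\langle z,f(x)\rangle-c(z)\big\}\quad\Longrightarrow\quad|r-x|<E(r).$$

*Proof.* Suppose that every nonempty finite $R\subset Q$ fails for some map $f_R$. Fix $R$ and let $\Sigma$ be the simplex of probability vectors $\lambda=(\lambda_r)_{r\in R}$. For $r\in R$ let $\Sigma_r$ consist of those $\lambda$ for which there is $x\in Q$ with
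$$|r-x|\ge E(r)\qquad\text{and}\qquad\lambda_r\exp\langle r,f_R(x)\rangle\ge\lambda_z\exp\langle z,f_R(x)\rangle\quad\text{for all }z\in R. \tag{4.1}$$
Each $\Sigma_r$ is closed by compactness. Since no choice $c=-\log\lambda$ works, these sets cover $\Sigma$. Moreover, $\lambda\in\Sigma_r$ implies $\lambda_r>0$. Hence, for each $R'\subset R$, the face of vectors supported in $R'$ is covered by the sets $\Sigma_r$ with $r\in R'$.

The Knaster–Kuratowski–Mazurkiewicz lemma [12] states that closed sets with this covering property have a common point $\lambda$. All entries of this $\lambda$ are positive. Set $c_R:=-\log\lambda$, and let $G_R(r)$ be a point $x$ as in (4.1). Then $f_R,c_R,G_R$ satisfy (3.1) on $R$, and $|G_R(r)-r|\ge E(r)$ for all $r\in R$.

Take the nonempty finite subsets of $Q$ as index set. The families $\{R: r\in R\}$, $r\in Q$, have the finite intersection property, so some ultrafilter contains all of them. The limit map satisfies $|G(r)-r|\ge E(r)>0$ for every $r\in Q$, which contradicts Proposition 1. $\square$

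Let $A\subset\mathbb R^d$ be a finite set containing the standard basis vectors, and define
$$\nu_A(r):=\min\{|\langle a,r\rangle|:a\in A,\ \langle a,r\rangle\ne0\},\qquad \nu_A(0):=\infty.$$

**Proposition 2 (Lyapunov function).** *For $\varepsilon\in(0,\frac12]$ there is $\eta=\eta(A,\varepsilon)\in(0,\frac12]$ with the following property. For every $g$ satisfying Assumption 2 and every $L>0$ there are a finite set $R_L\subset[-L,L]^d$ and a function*
$$V(y)=\max_{r\in R_L}\{\langle r,y\rangle-c(r)\},\qquad c:R_L\to\mathbb R, \tag{4.2}$$
*such that the following holds, where $r$ is called active at $y$ if it attains the maximum.*

*(i) We have $\nu_A(r)\ge2\eta L$ for all $r\in R_L$.*

*(ii) If $|g(y)|\le L$ and $r$ is active at $y$, then $|r-g(y)|<\varepsilon\min\{L,\nu_A(r)\}$.*

*(iii) We have $0\in R_L$, and the compact polytope $P:=\{y\in\Omega:|g(y)|\le L,\ 0\text{ is active at }y\}$ satisfies*
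$$\{|g|\le\eta L\}\subset P\subset\{|g|<L/2\}.$$

*Proof.* Take $R$ from Theorem 1 for $E:=\varepsilon\min\{1,\nu_A\}$ and put $\eta:=\frac12\min\{1,\min_R\nu_A\}$. Given $g$ and $L$, apply the theorem to $f(x):=g^{-1}(Lx)$. Discard the points where $c=\infty$, and multiply the remaining slopes and offsets by $L$. This gives (i) and (ii).

If $r\ne0$ is active at a point with $|g(y)|\le L$, then $|r|\ge\nu_A(r)$, and so
$$|g(y)|>|r|-\tfrac12\nu_A(r)\ge\tfrac12\nu_A(r)\ge\eta L.$$
Thus only the slope $0$ can be active on the nonempty set $\{|g|\le\eta L\}$. This proves $0\in R_L$ and the first inclusion. The second one is (ii) for $r=0$. Finally, $P$ is the intersection of a compact box with finitely many closed half-spaces. $\square$

*Remark 2.* With $\phi$ from (1.3) one has
$$V(y)=\phi^*(y)-\min_{r\in R_L}\big\{D_\phi^y(r,g(y))+c(r)-\phi(r)\big\}.$$
The regions on which the slopes are active therefore form a weighted Bregman Voronoi diagram in the sense of [4].

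**Lemma 1.** *Let $V$ and $P$ be as in Proposition 2, and let $y:[0,T)\to\Omega$ be locally absolutely continuous. For almost every $t$ and every $r$ active at $y(t)$,*
$$\tfrac{\mathrm d}{\mathrm dt}V(y(t))=\langle r,\dot y(t)\rangle.$$
*If $y(0)\in P$ and this derivative is nonpositive for almost every $t$ with $|g(y(t))|\le L$, then $y(t)\in P$ for all $t$.*

*Proof.* Both $y$ and $V\circ y$ are locally absolutely continuous. The function $s\mapsto V(y(s))-\langle r,y(s)\rangle$ is minimal at $s=t$, which gives the formula at points of differentiability.

Up to the first time at which $|g(y)|=L$, we have $-c(0)\le V(y(t))\le V(y(0))=-c(0)$, and hence $y(t)\in P$. Since $|g|<L/2$ on the closed set $P$, there is no such time. $\square$

### 4.2 The reference point and a decay estimate

The following lemma provides the analogue of the Birch point of a class. The estimate uses Stewart's compactness argument [21].

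**Lemma 2.** *There is $\chi\ge1$, depending only on $S$, such that under Assumption 2 every class contains exactly one point $y^*$ with $g(y^*)\in S^\perp$, and*
$$|g(y)-g(y^*)|\le\chi\operatorname{dist}(g(y),S^\perp)\qquad\text{for all }y\text{ in the class}.$$

*Proof.* Let $y_0$ belong to the class. The function $\phi-\langle y_0,\cdot\rangle$ is differentiable and coercive, because each of its summands is strictly convex and has a critical point. Its minimizer $x^*$ on $S^\perp$ satisfies $g^{-1}(x^*)-y_0\in S$. We set $y^*:=g^{-1}(x^*)$.

We may assume $S\ne\{0\}$. Let $W$ be the closure of the set of unit vectors which have the same sign pattern as some element of $S$. Every $u\in W$ is a limit of vectors having the sign pattern of one fixed $s\in S$, and hence $\langle u,s\rangle>0$. So the compact set $W$ misses $S^\perp$, and we put $\chi:=1/\operatorname{dist}(W,S^\perp)$.

Since $g(y)-g(y^*)$ has the same sign pattern as $y-y^*\in S$, the estimate follows. It also implies uniqueness. $\square$

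Next we make Assumption (1A) quantitative.

**Lemma 3.** *Under (1A) there is $b>0$, depending only on the network, such that the reaction $j'$ in (1A) can be chosen with*
$$\langle z,\alpha_{j'}-\alpha_j\rangle\ge b\min\{|\langle z,v_l\rangle|:\langle z,v_l\rangle\ne0\}.$$

*Proof.* Fix $j$ and a sign pattern of $(\langle z,v_l\rangle)_l$ with $\langle z,v_j\rangle>0$. The vectors $z$ with this pattern for which all nonzero $|\langle z,v_l\rangle|$ are at least one form a closed polyhedron. On it, the function
$$z\mapsto\max\{\langle z,\alpha_{j'}-\alpha_j\rangle:\langle z,v_{j'}\rangle<0\}$$
is a maximum of a fixed finite family of linear functions, and it is positive by (1A). Minimizing it is a linear program which is bounded below, so the minimum is attained and positive. The claim follows by homogeneity, as there are finitely many reactions and sign patterns. $\square$

For the rest of this section, $A$ consists of the reaction vectors and the standard basis vectors, and
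$$B:=1+\max_{j,j'}|\alpha_j-\alpha_{j'}|_1,\qquad \varepsilon:=\min\Big\{\frac b{2B},\frac1{4\chi}\Big\},\qquad\eta:=\eta(A,\varepsilon). \tag{4.3}$$
These constants depend only on the network.

**Proposition 3 (Decay estimate).** *Let Assumptions 1 and 2 hold. There is $C_0>0$, depending only on the network, with the following property. Let $x^*\in S^\perp$ and $L\ge C_0(1+\log\kappa)$, and let $V$ be given by Proposition 2 for the map $g-x^*$. Then there is $\gamma>0$ such that for all $t$, all $y$ with $|g(y)-x^*|\le L$, and all $r$ active at $y$,*
$$\langle r,F(t,y)\rangle=0\quad\text{if }r\in S^\perp,\qquad\langle r,F(t,y)\rangle\le-\gamma\quad\text{if }r\notin S^\perp.$$

*Proof.* The first case holds because $F(t,y)\in S$. Let $r\notin S^\perp$, and put $x:=g(y)$ and $z:=x^*+r$. Then $\langle z,v_l\rangle=\langle r,v_l\rangle$ for all $l$, and $|x-z|<\varepsilon\nu_A(r)$.

By (1A), some reaction has $\langle r,v_l\rangle<0$. Let $\rho$ be the largest value of $\exp\langle\alpha_l,x\rangle$ among these reactions. If $\langle r,v_j\rangle>0$, then Lemma 3 provides $j'$ with $\langle r,v_{j'}\rangle<0$ and
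$$\langle x,\alpha_{j'}-\alpha_j\rangle\ge(b-B\varepsilon)\,\nu_A(r)\ge b\eta L.$$
Hence $\exp\langle\alpha_j,x\rangle\le\rho\exp(-b\eta L)$. We keep the negative term attaining $\rho$, and use $|r|\le L$ and $\nu_A(r)\ge2\eta L$. This gives
$$\langle r,F(t,y)\rangle\le\rho L\Big(-\frac{2\eta}\kappa+\kappa\exp(-b\eta L)\sum_j|v_j|_1\Big)\le-\frac{\rho L\eta}\kappa,$$
provided that $\exp(b\eta L)\ge\kappa^2\eta^{-1}\sum_j|v_j|_1$. This condition holds for a suitable $C_0$. Finally, $\rho$ has a positive lower bound on the set $|x-x^*|\le L$. $\square$

### 4.3 The main permanence theorem

**Theorem 2.** *For every endotactic network there is a constant $C$ with the following property. Let the rates satisfy (1B), let $g$ satisfy Assumption 2, and let $y$ be a maximal solution of (2.1). Let $y^*$ be the point of its class given by Lemma 2. Then $y$ is global, and*
$$|g(y(t))-g(y^*)|\le C\max\{|g(y(0))-g(y^*)|,\ 1+\log\kappa\}\qquad\text{for all }t\ge0, \tag{4.4}$$
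$$|g(y(t))-g(y^*)|\le C(1+\log\kappa)\qquad\text{for all sufficiently large }t. \tag{4.5}$$
*In particular, (2.1) is permanent.*

We comment on the statement before proving it.

*Remark 3.* The order $\log\kappa$ cannot be improved. For the network $0\rightleftharpoons X$ with rates $\kappa$ and $\kappa^{-1}$, one has $g(y^*)=0$, while $g(y(t))\to2\log\kappa$.

*Remark 4.* Although $C$ is independent of $g$, of the rates, and of the class, our argument gives no formula for it, since Theorem 1 is proved by contradiction. The time after which (4.5) holds may depend on all the data.

*Proof of Theorem 2.* Write $x(t):=g(y(t))$, $x^*:=g(y^*)$, and $L_0:=C_0(1+\log\kappa)$.

**Step 1 (Boundedness).** Let $L:=\max\{|x(0)-x^*|/\eta,L_0\}$ and apply Proposition 2 to $g-x^*$. Then $y(0)\in P$. By Proposition 3 and Lemma 1, the solution stays in the compact set $P\subset\Omega$. It is therefore global and satisfies $|x(t)-x^*|<L/2$, which gives (4.4).

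**Step 2 (Absorption).** Let $\Lambda:=\limsup_{t\to\infty}|x(t)-x^*|$, which is finite by Step 1, and suppose that $\Lambda>L_0$. Now let $V$ be the function for $g-x^*$ and $L:=2\Lambda$. There is $t_0$ such that $|x(t)-x^*|\le L$ for $t\ge t_0$. On $[t_0,\infty)$ the function $V\circ y$ is bounded and nonincreasing.

If no slope in $S^\perp$ were ever active after $t_0$, its derivative would be at most $-\gamma$ almost everywhere, which is impossible. So some $r\in S^\perp$ is active at a time $t_1\ge t_0$. Since $\langle r,y(t)\rangle$ is constant, for $t\ge t_1$ we have
$$V(y(t))\le V(y(t_1))=\langle r,y(t)\rangle-c(r).$$
Hence $r$ remains active. By Lemma 2, Proposition 2(ii), and (4.3),
$$|x(t)-x^*|\le\chi\operatorname{dist}(x(t),S^\perp)\le\chi\,|x(t)-x^*-r|\le\chi\varepsilon L\le\Lambda/2\qquad\text{for }t\ge t_1.$$
This contradicts the definition of $\Lambda$. Thus $\Lambda\le L_0$, and both estimates hold with $C:=\max\{1/\eta,2C_0\}$. $\square$

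## 5 Applications and limitations

### 5.1 The global attractor property

Consider (1.2) with constant rates $k_j>0$. A point $\bar y\in(0,\infty)^d$ is *complex balanced* if the fluxes $q_j:=k_j\prod_i\theta_i(\bar y_i)^{\alpha_{j,i}}$ satisfy
$$\sum_{j:\,\alpha_j=z}q_j=\sum_{j:\,\beta_j=z}q_j\qquad\text{for every complex }z.$$
In the next result the activities may be bounded, and the class may have equilibria on its boundary. It applies, for instance, to Hill functions $\theta_i(s)=s^{n_i}/(K_i+s^{n_i})$ with different exponents.

**Theorem 3.** *Let each $\theta_i:[0,\infty)\to[0,\infty)$ be continuous and strictly increasing with $\theta_i(0)=0$.*

*(a) Under Assumption 1, every bounded positive solution of (1.2) stays in a compact subset of $(0,\infty)^d$.*

*(b) If the rates are constant and a complex balanced point exists, then every class contains exactly one positive equilibrium. Every maximal positive solution in the class is global and converges to it.*

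*Proof.* (a) Change each $\theta_i$ beyond the range of the solution so that it becomes a homeomorphism of $[0,\infty)$. The curve still solves the modified equation, and (4.4) applies.

(b) The fluxes $q_j$ form a positive circulation on the reaction graph, so the network is weakly reversible. Following [11, 20], we use the Bregman distance
$$H(y):=\sum_i\int_{\bar y_i}^{y_i}\big(g_i(s)-g_i(\bar y_i)\big)\,\mathrm ds,\qquad g_i=\log\theta_i.$$
Its gradient is $u:=g(y)-g(\bar y)$. Complex balance gives $\sum_jq_j(\exp\langle\beta_j,u\rangle-\exp\langle\alpha_j,u\rangle)=0$, and hence
$$\frac{\mathrm d}{\mathrm dt}H(y)=-\mathcal D(y),\qquad\mathcal D(y):=\sum_jq_j\exp\langle\alpha_j,u\rangle\,\big(\exp\langle v_j,u\rangle-1-\langle v_j,u\rangle\big)\ge0.$$
Here $\mathcal D(y)=0$ if and only if $u\in S^\perp$. Each summand of $H$ is nonnegative and tends to infinity with $y_i$, so solutions are bounded. By (a), they stay in a compact subset of $(0,\infty)^d$ and are global.

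Along a solution, $t\mapsto\mathcal D(y(t))$ is integrable and uniformly continuous. So it tends to zero, and every limit point is a positive zero of $\mathcal D$. Two such zeros $y,y'$ in one class satisfy $\langle g(y)-g(y'),y-y'\rangle=0$ and therefore coincide. Hence the solution converges, and its limit is an equilibrium by continuity of the vector field. Since every positive equilibrium is a zero of $\mathcal D$, it is the only one in its class. $\square$

### 5.2 Products of Bregman projections

Let $\phi$ be a separable convex function whose conjugate has a single-valued gradient $g=\nabla\phi^*$. We do not require $\phi$ to be differentiable. Let $x_k=g(y_k)$, and let $x_{k+1}$ minimize $D_\phi^{y_k}(\cdot,x_k)$ over a polyhedron $\{x:\langle a,x\rangle\le b_{k,a}\text{ for }a\in A_k\}$. When Lagrange multipliers exist, the usual dual update (see, e.g., [13]) is
$$y_{k+1}=y_k-\sum_{a\in A_k}\lambda_{k,a}\,a,\qquad x_{k+1}=g(y_{k+1}),$$
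where $\lambda_{k,a}\ge0$, and $\langle a,x_{k+1}\rangle=b_{k,a}$ whenever $\lambda_{k,a}>0$. If all $A_k$ lie in one finite set $A$ and $|b_{k,a}|\le\delta$, this implies
$$y_k-y_{k+1}\in\operatorname{cone}\{a\in A:\langle a,g(y_{k+1})\rangle\ge-\delta\}, \tag{5.1}$$
where the cone of the empty set is $\{0\}$. The polyhedra may be used in any order and need not have a common point.

**Theorem 4.** *For every finite $A\subset\mathbb R^d$ there is a constant $C_A$ with the following property. For every separable map $g$ with nondecreasing components, every $\delta\ge0$, and every sequence in the domain of $g$ satisfying (5.1),*
$$\sup_k|g(y_k)|\le C_A\max\{|g(y_0)|,\delta\}.$$

*Proof.* We may enlarge $A$ by the standard basis vectors. Put $\varepsilon:=1/(2\max_{a\in A}|a|_1)$, $\eta:=\eta(A,\varepsilon)$, and $C_A:=1/\eta$. Fix $n\in\mathbb N$.

First let $g$ satisfy Assumption 2, and suppose that $L:=\max_{k\le n}|g(y_k)|$ exceeds $C_A\max\{|g(y_0)|,\delta\}$. Take $V$ and $P$ from Proposition 2, so that $y_0\in P$. Let $k<n$ and let $r$ be active at $y_{k+1}$. If $a\in A$ and $\langle a,r\rangle<0$, then
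$$\langle a,g(y_{k+1})\rangle\le\langle a,r\rangle+\tfrac12\nu_A(r)\le-\tfrac12\nu_A(r)\le-\eta L<-\delta.$$
Thus every generator $a$ of the cone in (5.1) satisfies $\langle a,r\rangle\ge0$. By convexity,
$$V(y_k)\ge V(y_{k+1})+\langle r,y_k-y_{k+1}\rangle\ge V(y_{k+1}).$$
Since $V\ge-c(0)=V(y_0)$, all of $y_0,\dots,y_n$ belong to $P$. This gives $L<L/2$, a contradiction.

For general $g$ and $\zeta>0$, the functions $s\mapsto g_i(s)+\zeta s$ are strictly increasing. On the finitely many coordinates of $y_0,\dots,y_n$ they agree with increasing homeomorphisms of $\mathbb R$. For these, (5.1) holds for $k<n$ with $\delta+O(\zeta)$ in place of $\delta$. We apply the first part, let $\zeta\to0$, and then let $n\to\infty$. $\square$

For $\phi(x)=\frac12\sum_iw_ix_i^2$, Theorem 4 shows that the bounds of [1, 3, 15] for unrelaxed projections in $\mathbb R^d$ hold uniformly in the weights $w_i>0$. It also covers entropy projections. For $\phi(x)=\frac12\sum_ix_i^2+\lambda|x|_1$, it bounds the sparse Kaczmarz method with exact steps [13] on inconsistent systems, uniformly in $\lambda$ and in the order of the rows.

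### 5.3 Beyond separability

Without separability, even the qualitative conclusion of Theorem 4 fails. Consider on $\mathbb R^3$ the function
$$\phi(x):=\sqrt{1+\omega(x)^2}+2x_1^2+2x_3^2,\qquad\omega(x):=x_2-2x_1x_3,$$
and put $s:=\omega/\sqrt{1+\omega^2}\in(-1,1)$. For $u\ne0$ we have
$$\langle u,\nabla^2\phi(x)u\rangle=\frac{\langle\nabla\omega,u\rangle^2}{(1+\omega^2)^{3/2}}+4u_1^2+4u_3^2-4su_1u_3>0.$$
Moreover,
$$\nabla\phi(x)=(4x_1-2sx_3,\ s,\ 4x_3-2sx_1)$$
is a diffeomorphism onto $\mathbb R\times(-1,1)\times\mathbb R$. The Bregman projection of $x$ onto an affine subspace is the point $x'$ of that subspace for which $\nabla\phi(x')-\nabla\phi(x)$ is orthogonal to it. We start from $(0,0,T)$ with $T>0$, where the gradient is $(0,0,4T)$, and project cyclically onto two planes and a line.

1. The projection onto $\{x_1=1\}$ is $(1,2T,T)$, with gradient $(4,0,4T)$.
2. The projection onto $\{x_2=x_3\}$ has a gradient of the form $(4,-\tau,4T+\tau)$. Along this line of gradients, $x_2-x_3$ has negative derivative in $\tau$, equals $T$ at $\tau=0$, and tends to $-\infty$ as $\tau\to1$. Hence it has a unique zero $\tau(T)\in(0,1)$, which depends continuously on $T$.
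3. The projection onto $\{x_1=x_2=0\}$ preserves the third component of the gradient. It is therefore $(0,0,T+\tau(T)/4)$.

The sequence $T_{n+1}=T_n+\tau(T_n)/4$ is increasing. It cannot converge, because $\tau$ is continuous and positive. Thus the orbit is unbounded.

It is also essential in Theorem 2 that each species has the same activity in all reactions, up to the bounded factors allowed by (1B). If the reactions $X\to2X$ and $2X\to X$ have the increasing rates $y^2$ and $y$, then $\dot y=y^2-y$, and solutions starting below one tend to zero. We do not know which non-separable free energies still lead to permanence, nor how the constants $C$ and $C_A$ grow with the size of the data.
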